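\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\dv}{div}

\begin{document}

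\title[Boundedness of valuations computing jumping numbers]
{Concavity of minimal $L^2$ integrals and boundedness of the valuations computing jumping numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the valuations computing a jumping number of a quasi-plurisubharmonic function on a projective manifold are all monomial on one simple normal crossing model. This model can be taken in a bounded family which depends only on the dimension and on the degrees involved. The analytic input is the concavity of minimal $L^2$ integrals on weakly pseudoconvex K\"ahler manifolds. As applications, we obtain a quantitative form of strong openness, and we show that Birkar's lower bound for log canonical thresholds of $n$-dimensional $\epsilon$-lc pairs of bounded degree has the exact order $\epsilon^n$.
\end{abstract}

\maketitle

\section{Introduction}

The multiplier ideal sheaf $\cI(\varphi)$ of a quasi-plurisubharmonic function $\varphi$ consists of the holomorphic germs $f$ with $|f|^2e^{-\varphi}$ locally integrable. A nonzero coherent ideal $\fq$ determines the jumping number $c^{\fq}(\varphi):=\sup\{c:\fq\subset\cI(2c\varphi)\}$, and on a compact manifold the strong openness theorem of Guan--Zhou \cite{GZ} says that this supremum is not attained. Jumping numbers also have a valuative description (see \cite{FJ,BFJ08,JM14}):
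\begin{equation}\label{eq:val}
c^{\fq}(\varphi)=\inf_{A(v)<+\infty}\frac{A(v)+v(\fq)}{v(\varphi)}.
\end{equation}
Here $A(v)$ is the log discrepancy of the valuation $v$, and $v(\varphi)$ is the limit, and also the supremum, of $v(\cI(2m\varphi))/m$. A valuation attaining the infimum is said to \emph{compute} $c^{\fq}(\varphi)$. The same formula holds for the jumping number $\lct^{\fq}(\fa_\bullet)$ of a graded sequence of ideals, with $v(\fa_\bullet)=\lim v(\fa_m)/m$ in place of $v(\varphi)$.

In \cite{JM12}, Jonsson--Musta\c{t}\u{a} conjectured that some, and even every, computing valuation is monomial on a suitable birational model, and they proved this in dimension two. In \cite{Xu}, Xu obtained one such valuation in every dimension when $\fq=\cO$, using Birkar's boundedness of complements \cite{Bi19}. Kim--Koll\'ar \cite{KiKo} treated log canonical plurisubharmonic functions. For general $\fq$, Bao--Guan--Yuan \cite{BGY} and Bao--Guan--Zhou \cite{BGZ} related the question to Zhou valuations.

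In that conjecture the model is allowed to depend on the valuation. For analytic singularities much more is true, since one log resolution carries all the computing valuations. A general $\varphi$ has no resolution, which leads to the following problem.

\begin{Problem}\label{pb:1}
Let $\varphi$ be a quasi-plurisubharmonic function on a projective manifold, with $c^{\fq}(\varphi)<+\infty$. Are all the valuations computing $c^{\fq}(\varphi)$ monomial on one and the same model? Can this model be bounded in terms of degrees alone?
\end{Problem}

Guan \cite{G} found that minimal $L^2$ integrals on sublevel sets of a plurisubharmonic function have a concavity property, and Guan--Mi--Yuan \cite{GMY} established it on weakly pseudoconvex K\"ahler manifolds. We apply their theorem on shrinking neighborhoods of the zero section of a negative line bundle. This yields a division theorem for initial forms, from which we answer both parts of Problem \ref{pb:1} affirmatively.

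\subsection{Boundedness of the valuations computing jumping numbers}
\

Let $X$ be a connected complex projective manifold of dimension $n$, and let $H$ be a very ample divisor on $X$. Degrees are taken with respect to $H$. Unless stated otherwise, a valuation is a nontrivial real valuation of $\C(X)$ which is trivial on $\C$.

A \emph{model} is a birational morphism $\pi:Y\to X$ from a projective manifold. A \emph{log smooth model} $(Y,D)$ is a model together with a reduced simple normal crossing divisor. Let $\xi$ be the generic point of a stratum of $D$, and let $y_1,\dots,y_r$ define the components of $D$ through $\xi$. Each nonzero $\lambda\in\R_{\ge0}^r$ gives a monomial valuation $v_\lambda$ with $v_\lambda(y_l)=\lambda_l$. These valuations form a finite union of simplicial cones, denoted by $\QM(Y,D)$.

\begin{Definition}
Let $Q$ be an effective integral divisor, and let $\Delta_1,\Delta_2,\dots$ be effective $\Q$-divisors on $X$. We call $(Q,\Delta_\bullet)$ \textbf{admissible} if
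$$A_j(v):=A_X(v)+v(Q)-v(\Delta_j)\ge0$$
for all $j$ and all valuations $v$. In this case we set
$$\cM=\cM(Q,\Delta_\bullet):=\{v:\lim_{j\to+\infty}A_j(v)=0\}.$$
\end{Definition}

\begin{Theorem}[Main theorem]\label{main}
For all $n$ and $d$ there is an integer $N=N(n,d)$ with the following property. Let $(Q,\Delta_\bullet)$ be admissible, and assume that $X$, $Q$ and all $\Delta_j$ have degree at most $d$. Then there is an effective divisor $B$ on $X$ with $\deg B\le N$ such that
$$\cM(Q,\Delta_\bullet)\subset\QM(Y,D)$$
for every log smooth model $(Y,D)$ with $D\supset\pi^{-1}(\operatorname{Supp}B)$.
\end{Theorem}

For $Q=0$ and one log canonical place of one pair, a statement of this kind is a step in Birkar's proof of the boundedness of Fano varieties \cite{Bi21}. It is obtained there from complements, which require an effective boundary. Our boundary $\Delta_j-Q$ need not be effective, and we use neither complements nor the minimal model program.

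\begin{Corollary}\label{cor:psh}
Assume that $\deg X\le d$ and that $\fq(H)$ is globally generated. The conclusion of Theorem \ref{main} holds, with a larger $N(n,d)$, for each of the following sets in place of $\cM$:

$(1)$ the valuations computing $c^{\fq}(\varphi)$, where $c^{\fq}(\varphi)\le d$ and $he^{-2\varphi}$ has semipositive curvature for some smooth metric $h$ on $H$;

$(2)$ the valuations computing $\lct^{\fq}(\fa_\bullet)$, where $\lct^{\fq}(\fa_\bullet)\le d$ and every $\fa_m(mH)$ is nonzero and globally generated.
\end{Corollary}

Any $\varphi$ and $\fq$ as in Problem \ref{pb:1} satisfy (1) for suitable $H$ and $d$. Case (2) includes the graded sequences on $\C^n$ for which $\fa_1$ contains a power of a maximal ideal. We do not assume that the individual valuations are quasi-monomial, as this comes out of the proof. The existence of a common model is a global phenomenon, and it can fail locally even for divisorial valuations.

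\begin{Remark}\label{rem:local}
On a bidisc there is a plurisubharmonic function with log canonical threshold $1$, computed by infinitely many divisorial valuations whose centers are distinct points accumulating at the origin. No proper modification makes all of them monomial with respect to one simple normal crossing divisor. See Section \ref{sec:local}.
\end{Remark}

\subsection{The optimal exponent in lower bounds for thresholds}
\

A pair is $\epsilon$-lc if every prime divisor over it has log discrepancy at least $\epsilon$. A central result of \cite{Bi21} states that, on an $\epsilon$-lc pair of dimension $n$ and degree at most $d$, every effective $\Q$-divisor $M\sim_\Q H$ has log canonical threshold at least some $t(n,d,\epsilon)>0$. For toric pairs, explicit bounds of this type were found by Ambro \cite{Am}.

\begin{Problem}\label{pb:2}
What is the order of the best $t(n,d,\epsilon)$ as $\epsilon\to0$? Is there a similar bound for all jumping numbers?
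\end{Problem}

We know of no earlier answer in arbitrary dimension. Theorem \ref{main} gives the following one.

\begin{Theorem}\label{thm:eps}
There is $c=c(n,d)>0$ with the following property. Let $Q$ be an effective integral divisor and $\Delta$ an effective $\Q$-divisor on $X$, where $X$, $Q$ and $\Delta$ have degree at most $d$. Put $A'(v):=A_X(v)+v(Q)-v(\Delta)$, and let $0<\epsilon\le1$. If $A'(\ord_E)\ge\epsilon$ for every prime divisor $E$ over $X$, then
$$A'(v)\ge c\,\epsilon^nA_X(v)\quad\text{for every valuation }v.$$
\end{Theorem}

\begin{Corollary}\label{cor:eps}
There is $c=c(n,d)>0$ such that the following hold for $0<\epsilon\le1$.

$(1)$ Let $\deg X\le d$, let $\fq(H)$ be globally generated, and let $he^{-2\varphi}$ be a semipositive metric on $H$. If $A_X(\ord_E)+\ord_E(\fq)-\ord_E(\varphi)\ge\epsilon$ for every prime divisor $E$ over $X$, then $c^{\fq}(\varphi)\ge1+c\,\epsilon^n$.

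$(2)$ Let $(X',B')$ be a normal projective $\epsilon$-lc pair of dimension $n$, with $B'$ an effective $\Q$-divisor. Let $H'$ be very ample with $(H')^n\le d$ and $B'\cdot(H')^{n-1}\le d$. Then $(X',B'+c\,\epsilon^nM)$ is log canonical for every effective $M\sim_\Q H'$.
\end{Corollary}

\begin{Remark}\label{rem:sharp}
Once $d$ is large in terms of $n$, the exponent $n$ cannot be lowered in Theorem \ref{thm:eps} or in either part of Corollary \ref{cor:eps}. See Section \ref{sec:sharp}.
\end{Remark}

The constants $N(n,d)$ and $c(n,d)$ come from a compactness argument and are not explicit.

\section{Preparation}

This section contains the $L^2$ estimate, the division theorem derived from it, and two further estimates on valuations.

\subsection{Minimal $L^2$ integrals on weakly pseudoconvex K\"ahler manifolds}
\

Let $M$ be a connected weakly pseudoconvex K\"ahler manifold. Let $b\not\equiv0$ be a holomorphic function on $M$ with $|b|<1$ and with nonempty zero set. Put $\psi=\log|b|^2$ and $T=-\sup_M\psi\ge0$. The sets $\{\psi<-t\}$ are weakly pseudoconvex, and $\cI(\psi)=(b)$. For a square integrable holomorphic form $F$ of top degree, let
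$$G(t):=\inf\Big\{\int_{\{\psi<-t\}}|F-bF'|^2:F'\in H^0(\{\psi<-t\},K_M)\Big\}.$$
The next statement is the case of trivial weight and trivial gain in \cite[Theorem 1.2 and Lemma 2.6]{GMY}.

\begin{Theorem}[Guan--Mi--Yuan]\label{thm:GMY}
The infimum $G(t)$ is attained. The function $G(-\log r)$ is concave on $(0,e^{-T}]$ and tends to $0$ as $r\to0$.
\end{Theorem}

Hence $G(T)\le e^tG(t)$ for all $t\ge0$. In other words, there is a holomorphic form $F'$ on $M$ such that
\begin{equation}\label{eq:conc}
\int_M|F-bF'|^2\le e^t\int_{\{|b|^2<e^{-t}\}}|F|^2\qquad(t\ge0).
\end{equation}

\subsection{Some properties of valuations}
\

For a log smooth model $(Y,D)$ we have, by \cite[\S5]{JM12},
\begin{equation}\label{eq:A}
A_X(v)=A_Y(v)+v(K_{Y/X}),\qquad A_Y(v)\ge v(D),
\end{equation}
and the inequality is an equality if and only if $v\in\QM(Y,D)$. If $D=\sum D_l$ contains the exceptional locus and the preimage of $Q+\Delta_j$, then
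\begin{equation}\label{eq:snc}
A_j(v)=\big(A_Y(v)-v(D)\big)+\sum_lv(D_l)A_j(\ord_{D_l}).
\end{equation}
If $(Q,\Delta_\bullet)$ is admissible on $X$, then $(Q_Y,\pi^*\Delta_\bullet)$ is admissible on $Y$ with the same set $\cM$, where $Q_Y:=\pi^*Q+K_{Y/X}$.

For a rational $n$-form $\theta$, put $A(v;\theta):=A_Y(v)+v(\dv_Y\theta)$, with $A(v;0)=+\infty$ (compare the weight functions of \cite{MN}). This does not depend on $Y$. We have $A(v;f\theta)=v(f)+A(v;\theta)$, and the value on a sum of forms is at least the minimum of the values. For nonzero rational functions $f=(f_1,\dots,f_n)$, write
$$\Omega_f:=d\log f_1\wedge\dots\wedge d\log f_n.$$

\begin{Lemma}\label{l:log}
We have $A(v;\Omega_f)\ge0$. If equality holds, then $v\in\QM(Y,D)$ for every log smooth model such that $D$ contains the zeros and poles of all $f_l$.
\end{Lemma}

\begin{proof}
On such a model $\dv_Y\Omega_f\ge-D$. Now apply \eqref{eq:A}.
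\end{proof}

We write $\cJ$ for algebraic multiplier ideals, and refer to \cite{La} for their properties.

\begin{Lemma}\label{l:norm}
$(1)$ If $E$ is an effective integral divisor of degree $m$ on $X$, then $|mH-E|$ is base point free, and $v(E)\le mA_X(v)$ for all $v$.

$(2)$ Let $(Q,\Delta_\bullet)$ be admissible, with every $H-\Delta_j$ nef. After a change of the $\Delta_j$ which can only enlarge $\cM$, we have $\Delta_j\sim_\Q H$ and $\cO(-Q)\subset\cJ(\Delta_j)$.
\end{Lemma}

\begin{proof}
(1) Fix $x\in X$. A general linear projection $p:X\to\PP^n$ is finite and \'etale at $x$, and its fiber through $x$ meets $E$ at most in $x$. So $p^*p_*E-E\in|mH-E|$ avoids $x$. Since $E$ has multiplicity at most $m$ everywhere, its log canonical threshold is at least $1/m$.

(2) The pair $(X,(1-\frac1j)\Delta_j-Q)$ has positive log discrepancies, and $H-(1-\frac1j)\Delta_j$ is ample. Add to $(1-\frac1j)\Delta_j$ a general $\Q$-divisor with small coefficients in this ample class. By Bertini's theorem and \eqref{eq:snc}, the log discrepancies remain positive. They are at most $A_j(v)+\frac1j(A_X(v)+v(Q))$, which tends to $0$ for $v\in\cM$.
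\end{proof}

We also use two standard facts on boundedness. First, subvarieties of bounded degree in a fixed projective space form a bounded family. This applies to $X$, since $h^0(H)\le n+\deg X$. Second, log resolutions of the members of a bounded family can be chosen in a bounded family, by resolution at generic points and Noetherian induction.

\subsection{A division theorem for initial forms}\label{sec:div}
\

Let $(Q,\Delta_\bullet)$ be admissible, with every $H-\Delta_j$ nef. Let $X\to\PP^s$ be a surjective morphism with $0\le s<n$. Put $k=\C(\PP^s)$, and let $X_k$ be the generic fiber. Let $v\in\cM$ have its center in $X_k$. Suppose that
\begin{itemize}
\item $\sigma\in H^0(X,H)$ does not vanish at the center of $v$;
\item $\omega\in H^0(X,K_X+2H)$ is such that $\dv\omega-Q$ is effective and does not contain the center of $v$.
\end{itemize}
We consider the finite dimensional $k$-spaces of rational functions
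\begin{equation}\label{eq:RW}
R_m:=\frac{H^0(X_k,mH)}{\sigma^m},\qquad W_m:=\frac{H^0(X_k,K_X+(m+2)H)}{\sigma^m\omega}.
\end{equation}
The following is a statement of Brian\c{c}on--Skoda type in the graded ring of $v$. The point is that $W_m$ does not depend on $p$ and $q$.

\begin{Proposition}\label{p:div}
Let $m,p,q$ be positive integers with $qm>p$. Let $a\in R_{m+p}$, $b\in R_p$ and $g\in R_{qm-p}$ be nonzero, and put $u=a^q/(gb^{q+1})$. Assume that $v(u)=0$, and that $v(P(u))>0$ for some monic polynomial $P$ over $k$. Then there is $\eta\in W_m$ with
$$v(\eta-a/b)>v(a/b).$$
\end{Proposition}

\begin{proof}
We regard $f\in R_i$ also as the section $f\sigma^i$, and write $\hat v(f)=v(f)+i$. Let $l=\deg P$ and $\rho:=(gb^{q+1})^lP(u)\in R_{lq(m+p)}$. There is $\kappa>0$ such that
$$\hat v(g)+(q+1)\hat v(b)=q\hat v(a),\qquad\hat v(\rho)\ge lq(\hat v(a)+\kappa).$$
Normalize $\Delta_\bullet$ by Lemma \ref{l:norm}, and fix $j$ with
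\begin{equation}\label{eq:j}
A_j(v)<\kappa/(q+1).
\end{equation}
Write $\Delta_j=\frac1{m_0}\dv S$ with $S\in H^0(X,m_0H)$. Put
$$m':=m+p+2,\qquad\tau:=v(a)+A_X(v)+v(Q).$$

\emph{Step 1: reduction to linear algebra.}
Take a log smooth model $(Y,D)$ such that $D$ passes through the center of $v$ and contains the divisors of the functions $b$, $g$, $S/\sigma^{m_0}$ and, if it is nonzero, $\rho$. Let $y_1,\dots,y_r$ define the components of $D$ through the center, and put $\lambda_i=v(y_i)>0$. Choose an affine neighborhood $U\subset Y_k$ of the center on which $\sigma\neq0$, the $dy_i$ are independent, and each of these functions is a unit times a monomial in $y$.

Let $\mathfrak c\subset\cO_U$ be generated by the monomials $y^\beta$ with $\sum\lambda_i(\beta_i+1)>\tau$. Let $V\subset H^0(X_k,K_X+m'H)$ be the space of twisted forms whose pull-back to $U$ has its coefficient in $\mathfrak c$. By \eqref{eq:A}, each $\theta\in V$ satisfies $A_X(v)+v(\theta)>\tau$, that is, $v(\theta)>v(a\omega)$. So it suffices to prove
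\begin{equation}\label{eq:goal}
a\omega\in b\,H^0(X_k,K_X+(m+2)H)+V.
\end{equation}

This can be checked after extending the field $k$. We embed $k$ in $\C$ as an abstract field. Then $X_k$ becomes a complex projective manifold $Z$, possibly disconnected, and $K_X$ becomes $K_Z$. Multiplier ideals commute with localization and with extension of the ground field, so $|\omega|^2|S|^{-2/m_0}$ is locally integrable on $Z$.

\emph{Step 2: applying the concavity.}
Let $L$ be the total space of $\cO_Z(-H)$, with fiber coordinate $\zeta$ and Fubini--Study norm $\|\zeta\|$. Sections of $iH$ are the holomorphic functions of weight $i$ on $L$. For $i\ge1$, sections of $K_Z+iH$ are the holomorphic top forms $\theta(z)\zeta^{i-1}dz\wedge d\zeta$ of weight $i$. For $x>0$, let $M_x\subset L$ be defined by
\begin{gather*}
\|\zeta\|<e^{-x},\qquad|b|<e^{-\hat v(b)x},\qquad|g|<e^{-\hat v(g)x},\\
|\rho|<e^{-lq(\hat v(a)+\kappa)x},\qquad|S|<e^{-m_0(v(\Delta_j)+1)x}.
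\end{gather*}
This is a circle invariant, relatively compact neighborhood of the zero section. The five conditions have the form $h_i<1$ with $h_i$ smooth and plurisubharmonic, and $\sum(1-h_i)^{-1}$ is an exhaustion. Hence $M_x$ is weakly pseudoconvex and K\"ahler.

Below, $C$ denotes constants independent of $x$. On $L$, the density of $|\omega|^2|S|^{-2/m_0}$ does not depend on $\zeta$. The first and last conditions therefore give
\begin{equation}\label{eq:vol}
\int_{M_x}|\omega|^2\le Ce^{-2(v(\Delta_j)+2)x}.
\end{equation}
Since $P$ is monic, $|a|^q\le C\max\{|gb^{q+1}|,|\rho|^{1/l}\}$ on $L$. Put $b_x=e^{\hat v(b)x}b$ and $t=2q\kappa x/(q+1)$. Then
\begin{equation}\label{eq:small}
|a|\le Ce^{-(\hat v(a)+\kappa)x}\quad\text{on }M_x\cap\{|b_x|^2<e^{-t}\}.
\end{equation}
Apply \eqref{eq:conc} to $b_x$ and $F=a\omega$ on each component of $M_x$. By \eqref{eq:vol} and \eqref{eq:small}, we obtain $\theta_x=a\omega-b\eta_x$, with $\eta_x$ holomorphic on $M_x$, such that
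$$\int_{M_x}|\theta_x|^2\le C\exp\Big(-2x\Big(\hat v(a)+v(\Delta_j)+2+\frac{\kappa}{q+1}\Big)\Big).$$
As $\hat v(a)+v(\Delta_j)+2=\tau+m'-A_j(v)$, inequality \eqref{eq:j} yields
\begin{equation}\label{eq:o}
e^{2(\tau+m')x}\int_{M_x}|\theta_x|^2\to0\qquad(x\to+\infty).
\end{equation}
Taking the component of weight $m'$ under the circle action does not increase the norm. So we may assume that $\eta_x\in H^0(Z,K_Z+(m+2)H)$.

\emph{Step 3: when $x$ goes to $+\infty$.}
Fix a point of $U_\C$ where $y_1=\dots=y_r=0$, and complete $y_1,\dots,y_r$ to local coordinates centered there. Use $\zeta=\sigma$ as fiber coordinate. For a small $\delta>0$ independent of $x$, the polydisc
$$|y_i|<\delta e^{-\lambda_ix}\ (i\le r),\qquad|y_i|<\delta\ (i>r),\qquad|\zeta|<\delta e^{-x}$$
maps into $M_x$, injectively outside an analytic subset. Write the pull-back of $\theta_x$ as $\sum_\beta c_\beta(\theta_x)y^\beta\zeta^{m'-1}dy\wedge d\zeta$. Orthogonality of monomials gives
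$$|c_\beta(\theta_x)|^2\exp\Big(-2x\Big(\sum_{i\le r}\lambda_i(\beta_i+1)+m'\Big)\Big)\le C_\beta\int_{M_x}|\theta_x|^2.$$
By \eqref{eq:o}, $c_\beta(\theta_x)\to0$ whenever $\sum_{i\le r}\lambda_i(\beta_i+1)\le\tau$.

As the point and $\beta$ vary, these linear functionals have common kernel $V_\C$. Thus $\theta_x\to0$ in the finite dimensional space $H^0(Z,K_Z+m'H)/V_\C$. All $\theta_x$ lie in the image of the affine subspace $a\omega+bH^0(Z,K_Z+(m+2)H)$, which is closed. This image therefore contains $0$, which is \eqref{eq:goal}.
\end{proof}

The exact rate $e^t$ in \eqref{eq:conc} is needed here. With $e^{\gamma t}$ and $\gamma>1$, the gain $\kappa/(q+1)$ would be lost for large $q$.

\subsection{Further results used in the proof of Theorem \ref{main}}
\

We identify the center of a valuation with its closure. The first lemma uses the tie-breaking perturbation of Kawamata and Shokurov.

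\begin{Lemma}\label{l:center}
Let $(Q,\Delta_\bullet)$ be admissible, with every $H-\Delta_j$ nef. For each $e<n$, the degrees of the distinct $e$-dimensional centers on $X$ of valuations in $\cM$ add up to at most $h^0(K_X+(n+2)H)$.
\end{Lemma}

\begin{proof}
Normalize $\Delta_\bullet$ by Lemma \ref{l:norm}. Let $v_1,\dots,v_l\in\cM$ have distinct $e$-dimensional centers, and let $Z$ be the union of these centers, with ideal $I$. Choose $p$ with $I(pH)$ globally generated, and then $j$ with $A_j(v_i)<v_i(I)/p$ for all $i$. Put
$$\cJ:=\cJ(\Delta_j\cdot I^{1/p}),\qquad\mathcal F:=(\cO(-Q)+\cJ)/\cJ\subset\cO/\cJ.$$
Outside $Z$ we have $\mathcal F=0$. By \eqref{eq:A} on a log resolution, every $f$ in the stalk of $\cJ$ at the center of $v_i$ satisfies $A_X(v_i)+v_i(f)\ge v_i(\Delta_j)+v_i(I)/p$. A local equation of $Q$ violates this inequality. Hence $\operatorname{Supp}\mathcal F=Z$.

Let $X_i$ be the intersection of $i$ successive general members of $|H|$, and put $\mathcal G_i=(K_X\otimes\cO/\cJ)|_{X_i}$. For $m\ge3$, the Nadel and Kodaira vanishing theorems show that $\mathcal G_0(mH)$ has no higher cohomology and that its sections lift to $H^0(K_X+mH)$. The exact sequences
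$$0\to\mathcal G_i((m-1)H)\to\mathcal G_i(mH)\to\mathcal G_{i+1}(mH)\to0$$
give the same two properties for $\mathcal G_i(mH)$ when $m\ge i+3$. In particular,
$$h^0(\mathcal G_e((n+2)H))\le h^0(K_X+(n+2)H).$$
By generality, $(K_X\otimes\mathcal F)|_{X_e}$ is a subsheaf of $\mathcal G_e$. Its support consists of $\deg Z$ points, so the left hand side is at least $\deg Z$.
\end{proof}

Part (1) of the next lemma is a version of the Lipschitz estimate in \cite{BFJ14}.

\begin{Lemma}\label{l:newton}
Let $(Y,D)$ be a log smooth model, and let $\xi$ be the generic point of a stratum with local equations $y_1,\dots,y_r$. Let $y_{r+1},\dots,y_n\in\cO_{Y,\xi}$ have algebraically independent residues. Assume that each $y_l$ is a quotient of two sections of $NH$. Let $\Delta$ be an effective $\Q$-divisor on $X$, and put $C_\Delta:=N^{n-1}\deg X\deg\Delta$.

$(1)$ We have $|v_\lambda(\Delta)-v_{\lambda'}(\Delta)|\le C_\Delta|\lambda-\lambda'|_1$ for all $\lambda,\lambda'\in\R^r_{\ge0}$.

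$(2)$ Let $v$ have center $\xi$ and $A_X(v)<+\infty$, and put $\lambda=(v(y_1),\dots,v(y_r))$. Let $\ell\ge1$, and assume that $\langle\lambda,\beta\rangle\ne0$ for all $\beta\in\Z^r$ with $0<|\beta|_\infty\le\ell$. Then
$$v(\Delta)\le v_\lambda(\Delta)+\frac{2nC_\Delta}{\ell}A(v;\Omega_y).$$
\end{Lemma}

\begin{proof}
By homogeneity we may assume that $\Delta$ is integral, of degree $m\geq1$. By Lemma \ref{l:norm}, it has a local equation $f$ at $\pi(\xi)$ which is a quotient of two sections of $mH$. The $dy_l$ form a basis of the differentials at $\xi$. Choose a coefficient field of $\widehat\cO_{Y,\xi}$ containing $\C(y_{r+1},\dots,y_n)$, and expand $f=\sum_{\beta\in\Z_{\ge0}^r}f_\beta y^\beta$.

(1) Let $\sum_i\Phi_i(y)f^i=0$ be the irreducible polynomial relation between $y_1,\dots,y_n,f$. If it involves $y_l$, then the other $n$ functions define a generically finite rational map. The degree of the relation in $y_l$ is at most the degree of this map, hence at most $C_\Delta$ by B\'ezout's inequality.

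A vertex $\beta$ of the Newton polyhedron of $f$ satisfies $v_\mu(f)=\langle\mu,\beta\rangle$ for some $\mu$ with positive, $\Q$-linearly independent entries. Two nonzero terms $\Phi_if^i$ and $\Phi_{i'}f^{i'}$ have the same $v_\mu$-value. So $(i-i')\beta$ is a difference of two points of $[0,C_\Delta]^r$. Thus all vertices lie in $[0,C_\Delta]^r$, which gives (1).

(2) Let $\mathcal B$ be the set of exponents with $f_\beta\ne0$ and $\langle\lambda,\beta\rangle=v_\lambda(f)$. It lies in a compact face of the Newton polyhedron, hence in $[0,C_\Delta]^r$. It also lies in a coset of the lattice $\Lambda:=\Z^r\cap\lambda^\perp$.

We claim that some polynomial $P$ of degree at most $2nC_\Delta/\ell$ vanishes at all points of $\mathcal B$ except exactly one. If $\mathcal B$ is one point, take $P=1$. Otherwise $C_\Delta>\ell$, and there is a prime $p$ between $C_\Delta/\ell$ and $2C_\Delta/\ell$. Nonzero vectors of $p\Lambda$ have norm greater than $C_\Delta$, so the points of $\mathcal B$ are distinct modulo $p\Lambda$. Every function $\Lambda/p\Lambda\to\mathbb F_p$ is a polynomial of degree at most $r(p-1)$ in lattice coordinates. So the integer matrix evaluating the monomials of degree at most $r(p-1)$ on $\mathcal B$ has rank $\#\mathcal B$ modulo $p$, hence also over $\Q$. The claim follows.

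Let $\partial_l=y_l\,\partial/\partial y_l$. The function
$$f':=P(\partial_1,\dots,\partial_r)f=\sum_\beta P(\beta)f_\beta y^\beta\in\cO_{Y,\xi}$$
has a single term of lowest weight, and this weight is $v_\lambda(f)$. Since $v\ge v_\lambda$ on $\cO_{Y,\xi}$, with equality on units and monomials, we get $v(f')=v_\lambda(f)$.

On the other hand, for any nonzero rational function $F$, the form $(\partial_lF/F)\Omega_y$ is obtained from $\Omega_y$ by replacing $y_l$ with $F$. Lemma \ref{l:log} gives $v(\partial_lF)\ge v(F)-A(v;\Omega_y)$. Hence $v(f')\ge v(f)-(\deg P)A(v;\Omega_y)$, and (2) follows.
\end{proof}

\section{Proofs of Theorem \ref{main}, Corollary \ref{cor:psh} and Remark \ref{rem:local}}

We first bound each valuation of $\cM$ separately, and then treat all of them at once.

\subsection{A uniform bound for one valuation}

\begin{Proposition}\label{p:one}
There is $N_1=N_1(n,d)$ with the following property. Under the assumptions of Theorem \ref{main}, for every $v\in\cM$ there are $f_1,\dots,f_n$, each a quotient of two sections of $N_1H$, such that $A(v;\Omega_f)=0$.
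\end{Proposition}

\begin{proof}
Suppose not. Then for every $i\ge1$ there are data $(X_i,H_i,Q_i,\Delta_{i,\bullet})$ of degrees at most $d$, and $v_i\in\cM(Q_i,\Delta_{i,\bullet})$, for which the conclusion fails with $N_1=i$, hence with every $N_1\le i$.

\emph{Step 1: a limit valuation and its centers.}
We use an ultrapower, as de Fernex--Musta\c{t}\u{a} did for thresholds in \cite{dFM}. Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, to which the words ``almost all'' refer. Let $\K=\C^{\mathbb N}/\mathcal U$, an algebraically closed field.

Any finite collection of varieties, morphisms, sheaves and sections over $\K$ is defined over a finitely generated $\C$-algebra $S\subset\K$. This inclusion is given by a sequence of closed points of $\operatorname{Spec}S$, almost all of which lie in any given nonempty open set. We denote specialization at the $i$-th point by a subscript $i$. A constructible property holds over $\K$ if and only if it holds for almost all $i$. Conversely, a sequence of members of a bounded family is the specialization of a member over $\K$. In particular, our data define $(X,H,Q)$ over $\K$.

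For $f\in\K(X)^*$, let $\nu(f)$ be the class of $(v_i(f_i))_i$ in the ordered group $\R^{\mathbb N}/\mathcal U$. Then $\nu$ is a Krull valuation, possibly of higher rank, which is trivial on $\K$. We claim:

\smallskip
$(*)$ \emph{If $Z$ is the center of $\nu$ on a model $Y$ of $X$, then $Z_i$ is the center of $v_i$ on $Y_i$ for almost all $i$.}
\smallskip

Choose $H_Y$ very ample with $H_Y-d\pi^*H$ ample. By Lemma \ref{l:norm}, $H_{Y,i}-\pi_i^*\Delta_{i,j}$ is nef for almost all $i$ and all $j$. By Lemma \ref{l:center}, the centers of the $v_i$ on $Y_i$ have bounded degree. So they are the specializations of a subvariety $Z'\subset Y$. By its definition, $\nu$ is nonnegative on $\cO_{Y,Z'}$ and positive on the maximal ideal. Thus $Z'=Z$, which proves $(*)$. In particular, $\nu$ is nontrivial.

\emph{Step 2: division for $\nu$.}
Let $\Gamma$ be the value group of $\nu$, and let $r\ge1$ be its rational rank. Let $k_\nu$ be the residue field of $\nu$, of transcendence degree $s$ over $\K$. Abhyankar's inequality gives $r+s\le n$. Choose $t_1,\dots,t_s$ whose residues form a transcendence basis, and put $k=\K(t_1,\dots,t_s)$. Then $\nu$ is trivial on $k$, and $k_\nu$ is algebraic over $k$.

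Take a model $Y$ on which the $t_l$ define a morphism to $\PP^s$. The center of $\nu$ dominates $\PP^s$, and by $(*)$ so does the center of $v_i$ for almost all $i$. Choose $H_Y$ as in Step 1, with $|K_Y+2H_Y-Q_Y|$ base point free. We can then choose $\sigma$ and $\omega$ on $Y$ as in Section \ref{sec:div}, relative to the center of $\nu$, and define $R_m$ and $W_m$ by \eqref{eq:RW}. By generic base change, for fixed $m$ a $k$-basis of $W_m$ specializes to a $k_i$-basis of the corresponding space $W_{m,i}$ for almost all $i$.

Fix inclusions $\Z^r\subset\Gamma\subset\Q^r$ of abstract groups. As in the theory of Newton--Okounkov bodies \cite{LM,KaKh}, let $\Sigma\subset\R^r$ be the convex hull of the points $\nu(f)/m$, where $m\ge1$ and $0\ne f\in R_m$. It contains $0$ and spans $\R^r$, so its interior $\Sigma^\circ$ is nonempty. We claim:

\smallskip
$(**)$ \emph{If $h\in\K(X)^*$ and $\nu(h)\in m\Sigma^\circ$, then $\nu(\eta-h)>\nu(h)$ for some $\eta\in W_m$.}
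\smallskip

Write $h=a/b$ with $a\in R_{m+p}$ and $b\in R_p$. For large $q_0$, the rational point $(q_0\nu(h)-\nu(b))/(q_0m-p)$ lies in $\Sigma$. It is therefore a rational convex combination of points $\nu(f)/m'$. Taking products, we find $q_1\ge1$ and $g_0\in R_{q_1(q_0m-p)}$ with $\nu(g_0)=q_1(q_0\nu(h)-\nu(b))$. Put $q=q_0q_1$ and $g=g_0b^{q_1-1}\in R_{qm-p}$. Then $u=a^q/(gb^{q+1})$ satisfies $\nu(u)=0$. Moreover $\nu(P(u))>0$, where $P$ is the minimal polynomial over $k$ of the residue of $u$. For almost all $i$, Proposition \ref{p:div} now gives $\eta_i\in W_{m,i}$ with
\begin{equation}\label{eq:etai}
v_i(\eta_i-h_i)>v_i(h_i).
\end{equation}

The coefficients of $\eta_i$ lie in $k_i$ and may have unbounded degree, so we argue indirectly. Suppose that $(**)$ fails for $h$. Choose a $k$-basis $e_1,\dots,e_l$ of $W_m$ adapted to the filtration by $\nu$, and put $e_0=h$. Then, for each $\alpha\geq0$, the residues of the quotients $e_\beta/e_\alpha$ with $\nu(e_\beta)=\nu(e_\alpha)$ are linearly independent over $k$.

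Take a model dominating $Y$ on which all $e_\beta/e_\alpha$ are morphisms to $\PP^1$. The residues are then rational functions on the center $Z'$ of $\nu$, which is generically finite over $\PP^s$. Over a dense open subset of $\PP^s$, they are pointwise independent sections of the direct image of $\cO_{Z'}$. Their independence therefore persists for almost all $i$. By $(*)$, it follows that
$$v_i\Big(\sum_{\alpha=0}^lc_\alpha e_{\alpha,i}\Big)=\min_{c_\alpha\ne0}v_i(e_{\alpha,i})\quad\text{for all }c_0,\dots,c_l\in k_i.$$
This contradicts \eqref{eq:etai}, and $(**)$ is proved.

\emph{Step 3: the equality $r+s=n$.}
Each graded piece of the filtration by $\nu$ on $W_m$ or $R_m$ embeds in a one-dimensional vector space over $k_\nu$. By $(**)$, the embedding is onto for the pieces of $W_m$ with value in $m\Sigma^\circ$. Hence
\begin{equation}\label{eq:count}
[k_\nu:k]\cdot\#(\Gamma\cap m\Sigma^\circ)\le\dim_kW_m<+\infty.
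\end{equation}
Choose $m_0$ such that $m_0\Sigma^\circ$ contains a closed unit cube $\Box$. Every class of $\Gamma/\Z^r$ meets $\Box$. So \eqref{eq:count} shows that $[k_\nu:k]$ is finite and that $\Gamma$ is a lattice.

For every $z\in\Sigma$, the cube $z+\Box\subset(m_0+1)\Sigma^\circ$ contains a point of $\Z^r$. By \eqref{eq:count} again, $\Sigma$ is bounded. Therefore
$$\dim_kR_m\le[k_\nu:k]\cdot\#(\Gamma\cap m\Sigma)=O(m^r).$$
Since $H_Y$ is ample on the generic fiber, $\dim_kR_m$ has order $m^{n-s}$. Thus $r=n-s$.

\emph{Step 4: returning to $v_i$.}
Choose $r$ functions with $\Q$-linearly independent $\nu$-values. Replace $Y$ by a higher log smooth model $(Y,D)$ such that $D$ contains the divisors of these functions and the support of $Q_Y$. The center $\xi$ of $\nu$ has dimension $s$, hence codimension $r$. The $r$ independent values are combinations of the values of the components of $D$ through $\xi$. So there are exactly $r$ such components, and $\xi$ is the generic point of a stratum. Their equations $y_1,\dots,y_r$ have independent values. Put $y_{r+l}=t_l$.

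Choose $N$ such that all $y_l$ are quotients of sections of $NH$, and put $\ell=4nN^{n-1}d^2$. For almost all $i$, the valuation $v_i$ has center $\xi_i$, and it is nonzero on the finitely many Laurent monomials in $y_1,\dots,y_r$ with exponent $0<|\beta|_\infty\le\ell$. Fix such an $i>N$ and drop the subscript $i$.

The form $\Omega_y$ generates $K_Y+D$ at $\xi$, so $A(v;\Omega_y)=A_Y(v)-A_Y(v_\lambda)$, where $\lambda_l=v(y_l)$. Also $v(Q_Y)=v_\lambda(Q_Y)$. Lemma \ref{l:newton} (2) gives, for every $j$,
$$A_j(v)=A_j(v_\lambda)+A(v;\Omega_y)-\big(v(\Delta_j)-v_\lambda(\Delta_j)\big)\ge\tfrac12A(v;\Omega_y).$$
Letting $j\to+\infty$, we obtain $A(v;\Omega_y)=0$. This contradicts the choice of $v_i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\

Fix a nonzero $\sigma\in H^0(X,N_1H)$, and let $\mathcal R=H^0(X,N_1H)/\sigma\subset\C(X)$. Its dimension is bounded in terms of $n$ and $d$. For a nonzero subspace $V\subset\mathcal R$ and a valuation $v$, put
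$$V^v:=\{f\in V:v(f)>\min_Vv\}.$$
On a model resolving the base locus of $V$, the space $V^v$ consists of the members whose moving part contains the center of $v$. The pairs $(X,V)$ form a bounded family. So these models, together with very ample divisors $H_Y$ such that $H_Y-d\pi^*H$ is ample, can be chosen in a bounded family. By Lemma \ref{l:center}, $V^v$ takes at most $C(n,d)$ values as $v$ runs over $\cM$.

The filtration of $\mathcal R$ by $v$ is the flag $\mathcal R\supset\mathcal R^v\supset(\mathcal R^v)^v\supset\cdots$. Hence $\cM$ gives at most $C(n,d)^{\dim\mathcal R}$ flags. Choose a basis adapted to each of them. Let $B$ be the sum of $\dv\sigma$ and of the divisors of all the sections in these bases. Then $\deg B$ is bounded in terms of $n$ and $d$.

Let $v\in\cM$, and take $f$ as in Proposition \ref{p:one}. Each $f_l$ is a quotient of two elements of $\mathcal R$. Any nonzero $g\in\mathcal R$ is a combination $\sum c_\alpha e_\alpha$ of elements of the basis adapted to $v$, with $v(e_\alpha)\ge v(g)$. Thus
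$$d\log g=\sum_\alpha\frac{c_\alpha e_\alpha}{g}\,d\log e_\alpha$$
has coefficients of nonnegative value. It follows that $\Omega_f$ is a combination of forms $\Omega_e$ with coefficients of nonnegative value, where $e$ runs over $n$-tuples of basis elements. Since $A(v;\Omega_f)=0$ and all $A(v;\Omega_e)\ge0$, some $e$ satisfies $A(v;\Omega_e)=0$. By Lemma \ref{l:log}, $v\in\QM(Y,D)$ whenever $D\supset\pi^{-1}(\operatorname{Supp}B)$. This proves Theorem \ref{main}.

\subsection{Proof of Corollary \ref{cor:psh}}\label{sec:cor}
\

Let $c$ be the jumping number. In case (1), put $\fb_m=\cI(2m\varphi)$ and choose positive rational numbers $c_m\uparrow c$. By Nadel vanishing and Castelnuovo--Mumford regularity, $\fb_m(K_X+(m+n+1)H)$ is globally generated. Hence so is $\fb_m(2mH)$ for large $m$. In case (2), put $\fb_m=\fa_m$ and $c_m=m\lct^{\fq}(\fa_m)$, so that $c_m\le c$ and $c_m\to c$. In both cases
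$$A_X(w)+w(\fq)\ge\frac{c_m}{m}w(\fb_m)$$
for all valuations $w$, and the difference of the two sides tends to $0$ if $w$ computes $c$.

Let $Q$ be the divisor of an element of a fixed basis of $H^0(\fq(H))$. For large $m$, let $E_m$ be a general member of $|\fb_m(2mH)|$, and put $\Delta_m=\frac{c_m}{m}E_m$. On a log resolution of $\fb_m$ and $Q$, the moving part of $E_m$ is smooth and transversal to the other components, and it has coefficient $c_m/m\le1$ in $\Delta_m$. By \eqref{eq:snc}, $(Q,\Delta_\bullet)$ is admissible, with degrees at most $2d^2$.

Every computing valuation with $v(Q)=v(\fq)$ belongs to $\cM(Q,\Delta_\bullet)$. Every valuation satisfies $v(Q)=v(\fq)$ for one of the at most $n+d$ choices of $Q$. It remains to apply Theorem \ref{main} to each choice and to add the resulting divisors.

\subsection{Proof of Remark \ref{rem:local}}\label{sec:local}
\

On $\{|z|<\frac12,\ |w|<\frac12\}$, put $w_k=2^{-k-1}$ and
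$$\varphi=\log|z|+\log\sum_{m\ge1}2^{-m}|z|^{1/m}\prod_{1\le k<m}|w-w_k|.$$
The series converges uniformly and each term has plurisubharmonic logarithm, so $\varphi$ is plurisubharmonic. Keeping only the $m$-th term shows that the threshold is at least $m/(m+1)$ everywhere. Hence it is at least $1$.

For every $k\ge1$ we have $e^\varphi\le|z|(|z|^{1/k}+|w-w_k|)$. So the monomial valuation at $(0,w_k)$ with $v_k(z)=k$ and $v_k(w-w_k)=1$ satisfies $v_k(\varphi)\ge k+1=A(v_k)$. Thus the threshold is $1$, and every $v_k$ computes it. The strata of a simple normal crossing divisor on a proper modification have a locally finite family of images, which cannot include all the points $(0,w_k)$.

\section{Proofs of Theorem \ref{thm:eps}, Corollary \ref{cor:eps} and Remark \ref{rem:sharp}}

As in \cite{Bi21}, the problem is reduced to lattice points in a cone of a bounded model. Since our model does not depend on $\epsilon$, Dirichlet's approximation theorem then gives the exponent.

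\subsection{Proof of Theorem \ref{thm:eps}}
\

Take a log resolution of $Q+\Delta$. Let $t$ be the minimum of $\frac12$ and of the numbers $A'(\ord_E)/A_X(\ord_E)$, where $E$ runs over the components of its normal crossing divisor. Formula \eqref{eq:snc}, applied to $A'$ and to $A_X$, gives $A'\ge tA_X$. We may assume that $t<\frac12$, so that equality holds at some $\ord_E$.

Put $\Delta'=(\Delta+(1-2t)Q)/(1-t)$, an effective $\Q$-divisor of degree at most $4d$. For $A_X(v)<+\infty$ we have
$$A_X(v)+v(2Q)-v(\Delta')=\frac{A'(v)-tA_X(v)}{1-t}\ge0,$$
with equality at $\ord_E$. Apply Theorem \ref{main} to $2Q$ and the constant sequence $\Delta'$. We get $\ord_E\in\QM(Y,D)$, where $(Y,D)\to X$ can be taken in a bounded family depending only on $n$ and $d$.

A multiple of $\ord_E$ is a monomial valuation $v_\lambda$ with $\lambda\in\R^r_{\ge0}$, $r\le n$ and $|\lambda|_\infty=1$. In a bounded family, the coefficients of $K_{Y/X}$ are bounded, and the functions $y_l$ of Lemma \ref{l:newton} can be chosen with bounded $N$. By part (1) of that lemma, there is $C=C(n,d)\ge1$ such that
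$$A'(v_\lambda)=tA_X(v_\lambda)\le Ct,\qquad|A'(v_\mu)-A'(v_{\mu'})|\le C|\mu-\mu'|_\infty$$
for all $\mu,\mu'\in\R_{\ge0}^r$.

Let $R=\lceil2C/\epsilon\rceil$. One coordinate of $\lambda$ equals $1$. So Dirichlet's theorem gives an integer $1\le l\le R^{n-1}$ and a nonzero $\beta\in\Z^r_{\ge0}$ with $|l\lambda-\beta|_\infty\le1/R$. The valuation $v_\beta$ is a positive integer multiple of the order along a prime divisor over $X$. Hence
$$\epsilon\le A'(v_\beta)\le CR^{n-1}t+\epsilon/2.$$
Since $R\le3C/\epsilon$, we obtain $t\ge(3C)^{-n}\epsilon^n$. This proves Theorem \ref{thm:eps}.

\subsection{Proof of Corollary \ref{cor:eps}}
\

(1) Replacing $\epsilon$ by $\epsilon/2$, we may assume that $\epsilon\le\frac12$. Take $Q$ and $E_m$ as in Section \ref{sec:cor}, and let $\Delta=E_m/m$. By \eqref{eq:snc}, the assumption of Theorem \ref{thm:eps} holds for large $m$, with degrees at most $2d$. Letting $m\to+\infty$ and varying $Q$, we get
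$$A_X(v)+v(\fq)-v(\varphi)\ge c\,\epsilon^nA_X(v).$$
Lemma \ref{l:norm}, applied to $E_m$, gives $v(\varphi)\le2dA_X(v)$. Now \eqref{eq:val} yields $c^{\fq}(\varphi)\ge1+c\,\epsilon^n/(2d)$.

(2) Choose a resolution $\pi:X\to X'$ and a very ample $H$ on $X$ in a bounded family. Let $p:X'\to\PP^n$ be a finite linear projection. The ramification divisor $Q$ of $p\circ\pi$ is linearly equivalent to $K_X+(n+1)\pi^*H'$, so it has bounded degree.

The effective divisor $\pi_*Q+B'\sim_\Q K_{X'}+B'+(n+1)H'$ is $\Q$-Cartier, and its degree $e$ with respect to $H'$ is bounded. It is dominated by $p^*p_*(\pi_*Q+B')\sim_\Q eH'$. So $\Delta:=\pi^*(\pi_*Q+B')$ is effective and of bounded degree. Moreover,
$$K_X+\Delta-Q=\pi^*(K_{X'}+B').$$
Thus $A'$ is the log discrepancy function of $(X',B')$. Theorem \ref{thm:eps} and Lemma \ref{l:norm} give
$$A'(v)\ge c\,\epsilon^nA_X(v)\ge\frac{c\,\epsilon^n}{\deg\pi^*H'}\,v(M),$$
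and $\deg\pi^*H'$ is bounded. This proves (2).

\subsection{Proof of Remark \ref{rem:sharp}}\label{sec:sharp}
\

For $n=1$, take a point of $\PP^1$ with coefficient $1-\epsilon$. Let $n\ge2$. Fix $\lambda=(1,\lambda_2,\dots,\lambda_n)$ with all $\lambda_l\ge1$ and with $(\lambda_2,\dots,\lambda_n)$ badly approximable (see \cite{Sch}). Then there is $c_1\in(0,\frac12)$ such that
$$|\beta-x\lambda|_1\ge c_1x^{-1/(n-1)}\quad\text{for }\beta\in\Z^n_{>0},\ x:=\min_l\beta_l/\lambda_l.$$
Let $\tau\in(0,\frac12)$ be such that $\mu:=|\lambda|_1-\tau$ is rational. Let $\fa$ be the ideal on $\PP^n$, cosupported at $0\in\C^n$, which is generated there by the powers $z_l^{\lfloor m/\lambda_l\rfloor}$. Let $\Delta$ be $\mu/m$ times a general member of $|\fa(m)|$, where $m$ is large, and let $Q=0$. Then $\deg\Delta\le|\lambda|_1$.

If $E$ is a prime divisor over $0$ and $\beta_l=\ord_E(z_l)$, then
$$A_{\PP^n}(\ord_E)-\frac\mu m\ord_E(\fa)\ge|\beta|_1-\mu x=|\beta-x\lambda|_1+\tau x\ge c_1\tau^{1/n}.$$
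The last inequality follows by comparing $x$ with $\tau^{-(n-1)/n}$. By Bertini's theorem and \eqref{eq:snc}, the pair $(\PP^n,\Delta)$ is $\epsilon$-lc with $\epsilon=c_1\tau^{1/n}$. On the other hand, for large $m$,
$$A'(v_\lambda)\le|\lambda|_1-\mu\big(1-|\lambda|_\infty/m\big)\le2\tau=2c_1^{-n}\epsilon^n.$$
The numbers $A_{\PP^n}(v_\lambda)$, $v_\lambda(\Delta)$ and $v_\lambda(z_1)$ are all at least $1$. Take for $\varphi$ a potential of $\Delta$, with $\fq=\cO$ and $H=\cO(\lceil|\lambda|_1\rceil)$, and take for $M$ the hyperplane $\{z_1=0\}$. Letting $\tau\to0$ shows that none of the three bounds holds with a smaller exponent.

\begin{thebibliography}{99}

\bibitem{Am} F. Ambro, Variation of log canonical thresholds in linear systems, Int. Math. Res. Not. (2016), 4418--4448.

\bibitem{BGY} S. Bao, Q. Guan and Z. Yuan, Zhou valuations and jumping numbers, arXiv:2311.06565.

\bibitem{BGZ} S. Bao, Q. Guan and L. Zhou, Algebraic Zhou valuations, arXiv:2505.19451.

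\bibitem{Bi19} C. Birkar, Anti-pluricanonical systems on Fano varieties, Ann. of Math. 190 (2019), 345--463.

\bibitem{Bi21} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. 193 (2021), 347--405.

\bibitem{BFJ08} S. Boucksom, C. Favre and M. Jonsson, Valuations and plurisubharmonic singularities, Publ. Res. Inst. Math. Sci. 44 (2008), 449--494.

\bibitem{BFJ14} S. Boucksom, C. Favre and M. Jonsson, A refinement of Izumi's theorem, in: Valuation theory in interaction, Eur. Math. Soc., 2014, 55--81.

\bibitem{dFM} T. de Fernex and M. Musta\c{t}\u{a}, Limits of log canonical thresholds, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 491--515.

\bibitem{FJ} C. Favre and M. Jonsson, Valuations and multiplier ideals, J. Amer. Math. Soc. 18 (2005), 655--684.

\bibitem{G} Q. Guan, A sharp effectiveness result of Demailly's strong openness conjecture, Adv. Math. 348 (2019), 51--80.

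\bibitem{GMY} Q. Guan, Z. Mi and Z. Yuan, Concavity property of minimal $L^2$ integrals with Lebesgue measurable gain II, arXiv, November 2022.

\bibitem{GZ} Q. Guan and X. Zhou, A proof of Demailly's strong openness conjecture, Ann. of Math. 182 (2015), 605--616.

\bibitem{JM12} M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier 62 (2012), 2145--2209.

\bibitem{JM14} M. Jonsson and M. Musta\c{t}\u{a}, An algebraic approach to the openness conjecture of Demailly and Koll\'ar, J. Inst. Math. Jussieu 13 (2014), 119--144.

\bibitem{KaKh} K. Kaveh and A. G. Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, Ann. of Math. 176 (2012), 925--978.

\bibitem{KiKo} D. Kim and J. Koll\'ar, Log canonical singularities of plurisubharmonic functions, arXiv:2312.16140.

\bibitem{La} R. Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.

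\bibitem{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, Convex bodies associated to linear series, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

\bibitem{MN} M. Musta\c{t}\u{a} and J. Nicaise, Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton, Algebr. Geom. 2 (2015), 365--404.

\bibitem{Sch} W. M. Schmidt, Diophantine approximation, Lecture Notes in Math. 785, Springer, 1980.

\bibitem{Xu} C. Xu, A minimizing valuation is quasi-monomial, Ann. of Math. 191 (2020), 1003--1030.

\end{thebibliography}

\end{document}
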